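\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\LR}{\operatorname{LR}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Selection Rules for Products of Nonsymmetric Macdonald Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Pieri-type formulas describe the product of a nonsymmetric Macdonald polynomial with an elementary symmetric function. In this paper we take the product $E_\lambda E_\mu$ of two arbitrary nonsymmetric Macdonald polynomials in $n$ variables and ask which $E_\nu$ occur in it. We show that $E_\nu$ can occur only if $2n-1$ explicit Littlewood--Richardson coefficients are all nonzero. We then show that for every $\lambda$, and every $\mu$ outside a hypersurface depending on $\lambda$, these conditions are also sufficient. Both results hold for the nonsymmetric Jack polynomials as well.
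\end{abstract}

\section{Introduction}

Fix $n\ge 2$ and variables $z=(z_1,\dots,z_n)$. Let $s_i$ exchange $z_i$ and $z_{i+1}$, and put
\begin{gather}
T_i:=t+\frac{tz_i-z_{i+1}}{z_i-z_{i+1}}(s_i-1),\qquad (\omega f)(z):=f(qz_n,z_1,\dots,z_{n-1}),\label{T}\\
Y_i:=t^{i-n}\,T_i\cdots T_{n-1}\,\omega\, T_1^{-1}\cdots T_{i-1}^{-1}.\notag
\end{gather}
For $\eta\in\Z^n$ the nonsymmetric Macdonald polynomial $E_\eta=E_\eta(z;q,t)$ \cite{Ch,Mac} is the Laurent polynomial in which $z^\eta$ has coefficient $1$ and which satisfies
\[
Y_iE_\eta=q^{\eta_i}t^{-l'_\eta(i)}E_\eta,\qquad
l'_\eta(i):=\#\{j<i:\eta_j\ge\eta_i\}+\#\{j>i:\eta_j>\eta_i\}.
\]
Negative parts are only a convenience, since $E_{\eta+(1^n)}=z_1\cdots z_nE_\eta$. We call any weakly decreasing integer vector $\kappa$ a partition, and write $P_\kappa$ for the symmetric Macdonald polynomial. The decreasing rearrangement of $\eta$ is $\eta^+$, and the sum of its parts is $|\eta|$. The $E_\eta$ form a basis over $\mathbb{Q}(q,t)$, so there are structure constants defined by
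\begin{equation}\label{c}
E_\lambda E_\mu=\sum_\nu c^{\nu}_{\lambda\mu}(q,t)\,E_\nu .
\end{equation}

The known results mostly concern special factors. Baratta \cite{B1} and Lascoux \cite{La} expanded $z_iE_\mu$ and $e_1E_\mu$, following the Jack case \cite{Mar2,FM} (see also \cite{Schu}), and Baratta went on to $e_rE_\mu$ \cite{B2}. In these formulas only a few of the $\nu$ of the right degree appear. They are constrained by an order introduced by Knop \cite{Kn}. For a general factor there are the alcove walk formulas of Yip \cite{Yip}. Their terms have both signs, so they do not show which coefficients vanish.

The objective of this paper is to find the selection rule for the general product (\ref{c}). For $\lambda,\mu,\nu\in\Z^n$ let $\LR(\lambda,\mu;\nu)$ be the coefficient of the Schur polynomial $s_{\nu^+}$ in $s_{\lambda^+}s_{\mu^+}$, and put
\[
\varpi_j:=(0^{n-j},1^j),\qquad 0\le j<n .
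\]
The rule consists of the conditions
\begin{align}
\LR(\lambda,\ \mu-\varpi_j;\ \nu-\varpi_j)&\ne0\qquad(0\le j<n),\label{A}\\
\LR(\lambda-\varpi_j,\ \mu;\ \nu-\varpi_j)&\ne0\qquad(0\le j<n).\label{B}
\end{align}
The two conditions with $j=0$ coincide, so there are $2n-1$ in all. We prove two statements.
\begin{itemize}
\item If $c^\nu_{\lambda\mu}\neq0$ then (\ref{A}) and (\ref{B}) hold (Theorem \ref{main}).
\item For each $\lambda$ there is a nonzero polynomial $Q_\lambda$ such that, when $Q_\lambda(\mu)\ne0$, we have $c^\nu_{\lambda\mu}\neq0$ if and only if (\ref{A}) and (\ref{B}) hold (Theorem \ref{converse}).
\end{itemize}
The same statements hold for $P_\kappa E_\mu$ with (\ref{A}) alone. We expect the conditions to be sufficient for every $\mu$, but we have not proved this.

The condition with $j=0$ restricts the shape $\nu^+$. For example, no rearrangement of $(4,2,1,1)$ occurs in any of the products with $\lambda^+=\mu^+=(2,2,0,0)$. Its symmetric shadow is a conjecture made by Stanley for Jack polynomials \cite[Section 8]{St}; see \cite{Na} for related work with three parts. The conditions with $j>0$ have no symmetric counterpart. They select among the rearrangements of a shape, and for the factor $e_r$ they reduce to the constraint of \cite{Kn,FM}.

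The strategy is as follows. It suffices to treat $t=q^k$ with $k$ a positive integer. In Section \ref{weyl} we write $E_\eta$ as a sum of $n!$ rational functions whose poles cancel in pairs. This is a nonsymmetric version of Chalykh's Weyl formula for $P_\kappa$ \cite{Cha}. In Section \ref{walls} we form from three such sums a residue depending on real parameters, and show that it vanishes outside the cone of Horn's problem. The method is modelled on wall crossing for Jeffrey--Kirwan residues \cite{GK,SV}, but the proofs are elementary. Section \ref{product} identifies $c^\nu_{\lambda\mu}$ with this residue, and Section \ref{symmetric} treats a symmetric factor. In Section \ref{limit} we pass to the Jack limit and prove the converse. That argument uses the nil Hecke ring \cite{KK} and a refinement of the theorem of Haines and Ng\^o on admissible sets \cite{HN}.

\section{Hecke Operators and a Weyl-Type Formula}\label{weyl}

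Let $\E_\kappa$ be the span of the $E_\eta$ with $\eta^+=\kappa$, and let $\delta:=(n-1,\dots,1,0)$. We use four standard facts \cite{BF,Mar1,Mac}. The first three hold both for indeterminate $t$ and for $t=q^k$, where $k$ is a positive integer and $q$ is an indeterminate.

\begin{itemize}
\item[(a)] $T_iE_\eta$ is a combination of $E_\eta$ and $E_{s_i\eta}$, and the coefficient of $E_{s_i\eta}$ is nonzero. The joint eigenvalues of the $Y_i$ are distinct. Hence $\E_\kappa$ is stable, and irreducible, under the $T_i$ and $\omega$.
\item[(b)] $z_n\omega E_\eta=q^{\eta_1}E_{\Phi\eta}$, where $\Phi\eta:=(\eta_2,\dots,\eta_n,\eta_1+1)$.
\item[(c)] The symmetriser $U^+:=\sum_{\sigma\in S_n}T_\sigma$ takes $E_\eta$ to a nonzero multiple of $P_{\eta^+}$. The space $\E_{\kappa+\delta}$ contains $V_t\,P_\kappa(z;q,qt)$, where $V_t:=\prod_{i<j}(tz_i-z_j)$, and each $T_i$ acts on this polynomial as $-1$.
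\item[(d)] Let $t=q^k$, $f^*(z;q):=f(z^{-1};q^{-1})$ and
\[
\Delta:=\prod_{i<j}(z_i/z_j;q)_k\,(qz_j/z_i;q)_k .
\]
Then the constant term $\CT(\Delta E_\eta E_\nu^*)$ is nonzero exactly when $\eta=\nu$.
\end{itemize}

\begin{lemma}\label{shift}
The space $z^{\varpi_j}\E_\kappa$ is spanned by the $E_\nu$ with $(\nu-\varpi_j)^+=\kappa$.
\end{lemma}

\begin{proof}
We have $(z_n\omega)^j=z^{\varpi_j}\omega^j$ and $\omega\E_\kappa=\E_\kappa$. Also $\Phi^{-j}\nu$ is a rearrangement of $\nu-\varpi_j$. Now use (b).
\end{proof}

For the rest of this section $t=q^k$. The zeros of $\Delta$ are simple and lie on the hyperplanes
\begin{equation}\label{zeros}
z_i=q^mz_j\qquad(i<j,\ -k<m\le k).
\end{equation}
For $x\in\mathbb{R}^n$ and $S\subseteq\{1,\dots,n\}$ write
\[
x(S):=\sum_{i\in S}x_i,\qquad b_S:=\tfrac12|S|\,(n-|S|),\qquad \rho:=\delta-\tfrac{n-1}{2}(1^n).
\]
Permutations act on vectors by $(ux)_{u(i)}=x_i$. For a rational function $R$ let $\deg_SR$ be its degree in $\xi$ after the substitution $z_i\mapsto\xi z_i$ for $i\in S$.

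We call a family $\Psi=(\Psi_u)_{u\in S_n}$ of rational functions, over a field containing $\mathbb{Q}(q)$, \emph{split} if
\begin{itemize}
\item[(S1)] each $\Delta\Psi_u$ is a Laurent polynomial;
\item[(S2)] for each transposition $(ij)$, the function $\Psi_u+\Psi_{(ij)u}$ has no pole on any hyperplane $z_i=cz_j$ with $c\neq 0$.
\end{itemize}
The sum $\sum_u\Psi_u$ is then a Laurent polynomial. A split family has \emph{type} $\kappa$ if its members are homogeneous of degree $|\kappa|$ and
\begin{itemize}
\item[(S3)] $\deg_S\Psi_u\le (\kappa+k\rho)(u^{-1}S)-kb_S$ for all $u$ and $S$.
\end{itemize}
Let $\M_k(\kappa)$ be the space of sums of split families of type $\kappa$ over $\mathbb{Q}(q)$.

Let $S_n$ act on families by $(\sigma\Psi)_u:=\sigma(\Psi_{\sigma^{-1}u})$. The formula (\ref{T}) for $T_i$ then makes sense on families, and the Hecke relations still hold. Put $(\omega\Psi)_u:=\omega(\Psi_{c^{-1}u})$, where $c(i)=i-1 \pmod n$. These operators commute with summation over $u$.

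\begin{lemma}\label{stable}
If $\Psi$ is split of type $\kappa$, so are $T_i\Psi$ and $\omega\Psi$.
\end{lemma}

\begin{proof}
The operator $\omega$ permutes the hyperplanes (\ref{zeros}), so the claim for $\omega\Psi$ follows from the definitions. For $T_i\Psi$, condition (S3) holds because the rational coefficient in (\ref{T}) has $\deg_S=0$ for all $S$. Conditions (S1) and (S2) are immediate for every pair of variables other than $z_i,z_{i+1}$.

For that pair, $s_i\Psi$ has at most simple poles on $z_i=q^mz_{i+1}$ with $-k\le m<k$. The pole with $m=-k$ is cancelled by the factor $tz_i-z_{i+1}$. On $z_i=z_{i+1}$ the function
\[
(s_i\Psi-\Psi)_u=s_i(\Psi_u+\Psi_{s_iu})-(1+s_i)\Psi_u
\]
is regular. Indeed the first term is regular by (S2), and the second is $s_i$-invariant with at most a simple pole. This proves (S1). Finally $(T_i\Psi)_u+(T_i\Psi)_{s_iu}=T_i(\Psi_u+\Psi_{s_iu})$, which gives (S2).
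\end{proof}

\begin{proposition}\label{weylformula}
For $t=q^k$ we have $\E_\kappa\subseteq\M_k(\kappa)$. Moreover, if $f\in\M_k(\kappa)$ then $f^*\in\M_k((-\kappa)^+)$.
\end{proposition}

\begin{proof}
By Lemma \ref{stable} and (a), it is enough for the first claim to show that $P_\kappa(z;q,q^k)\in\M_k(\kappa)$. We use induction on $k$. Note that $\deg_SV_t=\frac{n-1}2|S|+b_S$. For $k=1$ we have the Schur polynomial, and may take $\Psi_u=\operatorname{sgn}(u)\,z^{u(\kappa+\delta)}/V_1$.

Suppose the claim holds for $k$. By (c), $V_tP_\kappa(z;q,q^{k+1})$ is the sum of a split family $\Psi$ of type $\kappa+\delta$. The operator $\sum_\sigma(-t)^{-\ell(\sigma)}T_\sigma$ multiplies this polynomial by a nonzero scalar. Applying it to $\Psi$, we may assume that $T_i\Psi=-\Psi$ for all $i$. Since
\[
T_i+1=(1+s_i)\frac{z_i-tz_{i+1}}{z_i-z_{i+1}},
\]
this says that the family $\Psi':=\Psi/V_t$ is $S_n$-invariant.

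The poles of $\Psi'_u$ are simple and lie on $z_i=q^mz_j$ with $|m|\le k$, so (S1) holds for $k+1$. For $i<j$, the only possible pole of $\Psi'_u+\Psi'_{(ij)u}$ of the form $z_i=cz_j$ is $tz_i=z_j$. This function is symmetric in $z_i$ and $z_j$, so it does not have that pole either. Thus (S2) holds. Subtracting $\deg_SV_t$ turns (S3) for $(\kappa+\delta,k)$ into (S3) for $(\kappa,k+1)$. This completes the induction.

For the second claim take the family $(\Psi_{uw_0}^*)_u$, where $w_0$ reverses $1,\dots,n$. The involution $*$ preserves each hyperplane (\ref{zeros}), and homogeneity gives $\deg_S\Psi_u^*=\deg_{S^c}\Psi_u-|\kappa|$.
\end{proof}

\section{Constant Terms and Wall Crossing}\label{walls}

In this section $n\ge1$, and $R$ denotes a rational function whose denominator is a product of factors $z_i$ and $z_i-cz_j$. For $\pi\in S_n$ put $\pi[r]:=\{\pi_1,\dots,\pi_r\}$. Let $\CT_\pi R$ be the constant term of the expansion of $R$ in the regime $z_{\pi_1}\gg\dots\gg z_{\pi_n}$. Note that
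\begin{equation}\label{deg}
\CT_\pi R=0\quad\text{if }\deg_{\pi[r]}R<0\text{ for some }r .
\end{equation}

Let $x\in\mathbb{R}^n$ satisfy $|x|=0$, and $x(S)\ne0$ for all proper nonempty $S$. With $\mathbf{1}[\,\cdot\,]$ denoting an indicator, define
\begin{equation}\label{res}
\Res_xR:=\sum_{\pi\in S_n}\CT_\pi R\ \prod_{r=1}^{n-1}\Big(\mathbf{1}[x(\pi[r])>0]-\mathbf{1}[\pi_r>\pi_{r+1}]\Big).
\end{equation}
Signed sums of this kind are familiar from Harder--Narasimhan recursions \cite{Re}.

Now let $x$ be a generic point of the hyperplane $x(S)=0$. Let $R^S$ be the coefficient of $\xi^0$ in the expansion of $R$ at $\xi=\infty$, after the substitution $z_i\mapsto\xi z_i$ for $i\in S$. It is a finite sum of products of a function of $z_S:=(z_i)_{i\in S}$ and a function of $z_{S^c}$. Put
\[
\Res^S_xR:=\Res_{x|S}\,\Res_{x|S^c}\,R^S,
\]
where the two commuting operators act on $z_S$ and $z_{S^c}$, each set of variables taken in its natural order.

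\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] If $\deg_SR<0$ whenever $x(S)<0$, then $\Res_xR=\CT_{\mathrm{id}}R$.
\item[(ii)] When $x(S)$ passes from negative to positive values at a generic point $x$, the quantity $\Res_xR$ changes by $\Res^S_xR-\Res^{S^c}_xR$.
\item[(iii)] If $n\ge2$ and $R$ is a Laurent polynomial, then $\Res_xR=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By (\ref{deg}) we may replace every $\mathbf{1}[x(\pi[r])>0]$ in (\ref{res}) by $1$. Only $\pi=\mathrm{id}$ then survives.

(ii) For each $\pi$ with $\pi[r]=S$, the $r$th factor in (\ref{res}) increases by $1$. Since $x(S)=0$ on the hyperplane, the remaining factors are those of $\Res_{x|S}$ and $\Res_{x|S^c}$. These terms therefore contribute $\Res^S_xR$. The orderings that begin with $S^c$ contribute $-\Res^{S^c}_xR$.

(iii) Here $\Res_xR=\CT(R)\Res_x1$, and by (ii) $\Res_x1$ does not depend on $x$. Take $x=(1-n,1,\dots,1)$ and let $\pi_p=1$. If $p>1$ the factor with $r=p-1$ vanishes, and if $p=1$ the factor with $r=1$ vanishes.
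\end{proof}

A triple $\theta=(\theta^1,\theta^2,\theta^3)$ of weakly decreasing vectors in $\mathbb{R}^n$ is a \emph{Horn triple} if there are Hermitian matrices with these spectra and sum zero. We use two results of Klyachko \cite{Kl} and Knutson and Tao \cite{KT}; see also \cite{Fu}. First, the Horn triples form a closed convex cone. Second, for integer vectors,
\begin{equation}\label{horn}
\LR(\lambda,\mu;\nu)\ne0\iff(\lambda^+,\mu^+,(-\nu)^+)\text{ is a Horn triple.}
\end{equation}

Let $\Theta$ be the set of triples of strictly decreasing vectors with $\sum_i|\theta^i|=0$. For a triple $I=(I_1,I_2,I_3)$ of $r$-element subsets, $0<r<n$, put $\theta(I):=\sum_i\theta^i(I_i)$. We call $\{\theta(I)=0\}$ a \emph{wall}. Two triples give the same wall only if they are equal or complementary. Write $\theta_I$ for the triple of subvectors indexed by $I$.

Given split families $\Psi^1,\Psi^2,\Psi^3$ and a Laurent polynomial $g$, define for $u=(u_1,u_2,u_3)\in S_n^3$
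\[
R_u:=g\,\Delta\,\Psi^1_{u_1}\Psi^2_{u_2}\Psi^3_{u_3},\qquad u\theta:=u_1\theta^1+u_2\theta^2+u_3\theta^3 .
\]
For $\theta\in\Theta$ on no wall, put
\[
N(\theta):=\sum_u\Res_{u\theta}R_u .
\]
By Lemma \ref{basic}(ii), the jump of $N$ at a generic point $\theta$ of the wall $\theta(I)=0$ is
\begin{equation}\label{jump}
\sum_{|S|=r}\ \ \sum_{u:\ u_1I_1=u_2I_2=u_3I_3=S}\Big(\Res^S_{u\theta}R_u-\Res^{S^c}_{u\theta}R_u\Big).
\end{equation}

\begin{proposition}\label{crossing}
\begin{itemize}
\item[(i)] The jump (\ref{jump}) is zero unless both $\theta_I$ and $\theta_{I^c}$ are Horn triples.
\item[(ii)] If $\theta$ is not a Horn triple then $N(\theta)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $n$, for all ground fields at once. For $n=1$ there are no walls and every point of $\Theta$ is a Horn triple.

(i) By symmetry we may suppose that $\theta_I$ is not a Horn triple. Fix $S$ and the restrictions of the $u_i$ to $I_i^c$. Expand each $\Psi^i_{u_i}$ in powers of $\xi$, as in the definition of $R^S$. As the restriction of $u_i$ to $I_i$ varies, the coefficients of a given power of $\xi$ form a family in the variables $z_S$ over the field of rational functions of $z_{S^c}$. This family is split, because the expansion removes only those denominators that involve both sets of variables.

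The coefficients in the expansion of $g\Delta$ are Laurent polynomials times the weight $\Delta$ of the variables $z_S$. Hence the sum of $\Res_{u\theta|S}R_u^S$ over the restrictions of the $u_i$ to $I_i$ is a finite sum of quantities $N(\theta_I)$ in $r$ variables. These vanish by induction. The operator $\Res_{u\theta|S^c}$ does not depend on the restrictions being summed over, so the first terms of (\ref{jump}) sum to zero. The same argument, with the opposite expansion, applies to the second terms.

(ii) Choose a linear functional $\phi$ with $\phi(\theta)>0$ and $\phi\le0$ on all Horn triples. Let $\Omega$ be the convex set $\Theta\cap\{\phi>0\}$. If $\theta'_I$ and $\theta'_{I^c}$ are Horn triples then so is $\theta'$, by taking block diagonal matrices. So (i) shows that $N$ is constant on $\Omega$.

The triples of scalar vectors with sum zero form a linear space of Horn triples, so $\phi$ vanishes on them. We may therefore assume that each $|\theta^i|=0$. Then $\phi$ is positive at one of $(\theta^1,0,0)$, $(0,\theta^2,0)$ and $(0,0,\theta^3)$, say the first. So we may evaluate $N$ at a point of $\Omega$ where $\theta^1$ is generic and $\theta^2,\theta^3$ are so small that the signs of all $(u\theta)(S)$ depend only on $u_1$. Summing over $u_2$ and $u_3$ first gives
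\[
N=\sum_{u_1}\Res_{u_1\theta^1}\Big(g\cdot\Delta\Psi^1_{u_1}\cdot\sum_{u_2}\Psi^2_{u_2}\cdot\sum_{u_3}\Psi^3_{u_3}\Big).
\]
Each argument is a Laurent polynomial, so $N=0$ by Lemma \ref{basic}(iii).
\end{proof}

\section{The Product $E_\lambda E_\mu$}\label{product}

So far no use has been made of the degree bound (S3) in the residue. It identifies $N$ with a constant term, but at a point shifted by $k\rho$. The shift must then be removed.

\begin{proposition}\label{ct}
Let $f_i\in\M_k(\kappa^i)$ for $i=1,2,3$. If $\kappa=(\kappa^1,\kappa^2,\kappa^3)$ is not a Horn triple, then $\CT(\Delta f_1f_2f_3)=0$.
\end{proposition}

\begin{proof}
By homogeneity we may assume $\sum_i|\kappa^i|=0$. Form $N$ from split families for the $f_i$, with $g=1$. We write $\rho$ also for the triple $(\rho,\rho,\rho)$. Since $\deg_S\Delta=2kb_S$, condition (S3) gives
\begin{equation}\label{degR}
\deg_SR_u\le\kappa(I)+k\rho(I)-kb_S,\qquad I_i:=u_i^{-1}S .
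\end{equation}
Choose $\epsilon\in(0,1)$ such that $\kappa+\epsilon\rho$ is not a Horn triple. Let $\Omega\subset\Theta$ be a convex neighbourhood of the segment $\{\kappa+s\rho:\epsilon\le s\le k\}$. Take it so thin that each $\theta\in\Omega$ satisfies
\[
|\theta(I)-\kappa(I)-s\rho(I)|<\epsilon/2\quad\text{for all }I,
\]
for some $s\in[\epsilon,k]$.

Near the end $s=\epsilon$ we have $N=0$, by Proposition \ref{crossing}(ii). Near the end $s=k$, the inequality $(u\theta)(S)<0$ implies $\deg_SR_u<0$, by (\ref{degR}) and $b_S\ge\frac12$. There Lemma \ref{basic}(i) gives
\[
N=\sum_u\CT_{\mathrm{id}}R_u=\CT(\Delta f_1f_2f_3).
\]
It remains to show that $N$ has no jumps in $\Omega$.

Let $\theta\in\Omega$ be a generic point of a wall $\theta(I)=0$, and put $b:=r(n-r)/2$. By Proposition \ref{crossing}(i) we may assume that $\theta_I$ and $\theta_{I^c}$ are realised by Hermitian matrices $A_i'$ and $A_i''$ with $\sum A_i'=0$ and $\sum A_i''=0$. The operators $L_i:X\mapsto A_i'X-XA_i''$ on $r\times(n-r)$ matrices are Hermitian and invertible, and they sum to zero. The number of negative eigenvalues of $L_i$ is
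\[
m_i:=\#\{(a,a')\in I_i\times I_i^c:a>a'\}.
\]
The three positive subspaces have no common nonzero vector, so $m_1+m_2+m_3\ge 2b$. As $\rho(I_i)=b-m_i$, we obtain $\rho(I)\le b$. For the terms of (\ref{jump}), the bound (\ref{degR}) and $\theta(I)=0$ now give
\[
\deg_SR_u<(k-s)\rho(I)-kb+\epsilon/2\le-sb+\epsilon/2\le0 .
\]
Hence $R_u^S=0$. The same argument with $I^c$ gives $R_u^{S^c}=0$, so the jump vanishes.
\end{proof}

\begin{theorem}\label{main}
Let $\lambda,\mu,\nu\in\Z^n$. If $c^\nu_{\lambda\mu}(q,t)\ne0$, then for all $0\le j<n$
\[
\LR(\lambda,\mu-\varpi_j;\nu-\varpi_j)\ne0\quad\text{and}\quad\LR(\lambda-\varpi_j,\mu;\nu-\varpi_j)\ne0 .
\]
\end{theorem}

\begin{proof}
Suppose that $\LR(\lambda,\mu;\nu)=0$. At $t=q^k$, Propositions \ref{weylformula} and \ref{ct} together with (\ref{horn}) give $\CT(\Delta E_\lambda E_\mu E_\nu^*)=0$. By (d), $c^\nu_{\lambda\mu}(q,q^k)=0$. This holds for every positive integer $k$, so the rational function $c^\nu_{\lambda\mu}(q,t)$ is zero. Thus, for all partitions $\kappa,\kappa'$,
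\begin{equation}\label{spaces}
\E_\kappa\cdot\E_{\kappa'}\subseteq\bigoplus_{\kappa'':\ \LR(\kappa,\kappa';\kappa'')\ne0}\E_{\kappa''}.
\end{equation}
By Lemma \ref{shift}, $E_\lambda E_\mu$ lies in $z^{\varpi_j}\E_{\lambda^+}\E_{(\mu-\varpi_j)^+}$. Applying (\ref{spaces}) and then Lemma \ref{shift} again gives the first condition. The second follows on exchanging $\lambda$ and $\mu$.
\end{proof}

The vanishing persists under every specialisation of $q$ and $t$ at which the $E_\eta$ are regular.

\section{The Product $P_\kappa E_\mu$}\label{symmetric}

When one factor is symmetric, each of the conditions (\ref{A}) is sharp on its own, for every $\mu$.

\begin{corollary}\label{sym}
Let $\kappa,\kappa'$ be partitions, $\mu\in\Z^n$ and $0\le j<n$. Some $E_\nu$ with $(\nu-\varpi_j)^+=\kappa'$ occurs in $P_\kappa E_\mu$ if and only if $\LR(\kappa,\mu-\varpi_j;\kappa')\ne0$.
\end{corollary}

\begin{proof}
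Since $P_\kappa\in\E_\kappa$, necessity follows from Theorem \ref{main}. For sufficiency take first $j=0$. The operator $U^+$ commutes with multiplication by $P_\kappa$, so by (c) it takes $P_\kappa E_\mu$ to a nonzero multiple of $P_\kappa P_{\mu^+}$. The coefficient of $P_{\kappa'}$ in this product is nonzero, since at $q=t$ it is $\LR(\kappa,\mu;\kappa')$. So $P_\kappa E_\mu$ has a nonzero component in $\E_{\kappa'}$.

By (b) and the formula for $Y_1$, the operator $z_nT_{n-1}^{-1}\cdots T_1^{-1}$ takes each $E_\eta$ to a nonzero multiple of $E_{\Phi\eta}$. It also commutes with $P_\kappa$. Its $j$th power therefore reduces the general case to $j=0$.
\end{proof}

Write $\mu\preceq\nu$ if $(\mu-\varpi_j)^+\subseteq(\nu-\varpi_j)^+$ for all $j$. This says that the sorted numbers $n\mu_i-i$ are termwise at most the sorted numbers $n\nu_i-i$, which is Knop's order \cite{Kn}. For $\kappa=(1^r)$ the classical Pieri rule turns (\ref{A}) into
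\[
|\nu|=|\mu|+r,\qquad\mu\preceq\nu\preceq\mu+(1^n).
\]
For $r=1$ these are exactly the $\nu$ that index the Pieri-type formula of \cite{B1}.

\section{The Classical Limit and the Converse}\label{limit}

Setting $t=q^k$ and letting $q\to1$ gives the nonsymmetric Jack polynomials $E_\eta(z;k)$, with Jack parameter $\alpha=1/k$. Their structure constants are limits of the $c^\nu_{\lambda\mu}$. So Theorem \ref{main} holds for them, and a converse for them implies the converse for the Macdonald polynomials. In this section $E_\eta$ denotes the Jack polynomial, and $k$ is an indeterminate unless it is given a value.

Let $W$ be the group of maps $v\mapsto\beta+\sigma v$ of $\mathbb{R}^n$, with $\beta\in\Z^n$ and $\sigma\in S_n$. It acts on Laurent polynomials by $wz^\gamma=z^{w\gamma}$, so the translation $\tau_\gamma$ acts as multiplication by $z^\gamma$. Put
\[
a_i(v):=v_{i+1}-v_i\ \ (1\le i<n),\qquad a_0(v):=v_1+1-v_n .
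\]
The alcove $\mathfrak{a}$ on which all $a_i$ are positive has the vertices $\varpi_j$, modulo $(1^n)$. The reflections in its walls are $s_0,\dots,s_{n-1}$, where $s_0=\Phi^{-1}s_{n-1}\Phi$.

Each element of $W$ has a reduced expression $\Phi^ms_{i_1}\cdots s_{i_l}$. Let $\le$ denote the Bruhat order on $W$, and also the order it induces on $\Z^n=W\cdot0$. With $\trianglelefteq$ the dominance order on partitions of equal size, the tableau criterion \cite[Sections 2.6 and 8.3]{BB} reads
\begin{equation}\label{tableau}
\begin{aligned}
\gamma\le\lambda&\iff(\gamma-\varpi_i)^+\trianglelefteq(\lambda-\varpi_i)^+\text{ for all }i,\\
w\le y&\iff w\varpi_j\le y\varpi_j\text{ for all }j .
\end{aligned}
\end{equation}

Put $\tilde\eta:=\eta-k\,l'_\eta$. The recursion of Knop and Sahi \cite{KS} is
\begin{equation}\label{ks}
E_{\Phi\eta}=\Phi E_\eta,\qquad E_{s_i\eta}=\Big(s_i+\frac{k}{a_i(\tilde\eta)}\Big)E_\eta\quad(\eta_i<\eta_{i+1}).
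\end{equation}
By induction and the lifting property of the Bruhat order, it shows that for $k>0$ the coefficient of $z^\gamma$ in $E_\lambda$ is positive if $\gamma\le\lambda$, and zero otherwise.

\begin{proposition}\label{generic}
Let $f=\sum_\gamma K_\gamma z^\gamma$ be a homogeneous Laurent polynomial whose coefficients $K_\gamma\in\mathbb{Q}(k)$ are nonnegative for $k>0$. There is a nonzero polynomial $Q$ with the following property. If $Q(\mu)\ne0$, and $w\le\tau_\gamma$ for some $\gamma$ with $K_\gamma\ne0$, then $E_{w\mu}$ occurs in $fE_\mu$.
\end{proposition}

\begin{proof}
Put $\hat E_\eta:=E_\eta/E_\eta(1^n)$. By (\ref{ks}) we have $\Phi\hat E_\eta=\hat E_{\Phi\eta}$ and, for $0\le i<n$ with $a_i(\eta)\ne0$,
\[
s_i\hat E_\eta=\hat E_{s_i\eta}-\frac{k}{a_i(\tilde\eta)}\big(\hat E_\eta-\hat E_{s_i\eta}\big).
\]
In these cases the map $\eta\mapsto\tilde\eta$ commutes with $\Phi$ and $s_i$. On functions of $v\in\mathbb{R}^n$ define
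\[
\partial_ig:=(g-g\circ s_i)/a_i,\qquad G_ig:=g\circ s_i-k\,\partial_ig .
\]
For a reduced expression $y=\Phi^ms_{i_1}\cdots s_{i_l}$ write
\begin{align*}
G_{i_l}\cdots G_{i_1}(g\circ\Phi^m)(v)&=\sum_{w\le y}F_{y,w}(v;k)\,g(wv),\\
D_yg(v):=\partial_{i_l}\cdots\partial_{i_1}(g\circ\Phi^m)(v)&=\sum_{w\le y}e_{y,w}(v)\,g(wv).
\end{align*}
Thus $F_{y,w}=(-k)^le_{y,w}+O(k^{l-1})$. Suppose that the parts of $\mu$ are far apart, in terms of $f$. Then the $w\mu$ that arise are distinct, and the coefficient of $\hat E_{w\mu}$ in $f\hat E_\mu$ is $F_w(\tilde\mu;k)$, where
\[
F_w:=\sum_{\gamma:\ w\le\tau_\gamma}K_\gamma F_{\tau_\gamma,w}.
\]

We claim that for $v\in\mathfrak{a}$ and $y\ge w$, the number $e_{y,w}(v)$ is nonzero and has the sign of $e_{w,w}(v)$. This is a known positivity property of the nil Hecke ring, and we include the short proof. The $\partial_i$ satisfy the braid relations and $\partial_i^2=0$ \cite{KK}. So $D_y$ depends only on $y$, and a non-reduced word gives zero. Also $e_{w,w}(v)\neq0$, being a product of reciprocals of affine roots.

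Fix $v_0\in\mathfrak{a}$ and put $p(v):=\frac12\|v-v_0\|^2$. For the reflection $s$ in an affine root $a$ we have $p(sv)-p(v)=a(v)a(v_0)$. It follows that $p(yv)>p(wv)$ for $y>w$ and $v\in\mathfrak{a}$. It also follows that $\partial_{i_j}(p\circ\Phi^ms_{i_1}\cdots s_{i_{j-1}})$ is a negative constant for each $j$. Applying the Leibniz rule to $D_y(pg)$ and taking the coefficient of $g(wv)$ therefore gives
\[
\big(p(yv)-p(wv)\big)\,e_{y,w}(v)=\sum_{y'}h_{y,y'}\,e_{y',w}(v).
\]
Here $y'$ runs over the elements covered by $y$, and the $h_{y,y'}$ are positive constants. The claim follows by induction on the length of $y$.

The length $\ell(\tau_\gamma)=\sum_{i<j}|\gamma_i-\gamma_j|$ has the parity of $(n-1)|\gamma|$, which is the same for all monomials of $f$. So for fixed $v\in\mathfrak{a}$ and large $k$, all terms of $F_w(v;k)$ with $K_\gamma\ne0$ are nonzero and have the same sign. Hence $F_w$ is a nonzero rational function of $(v,k)$ for each of the finitely many $w$ in the statement.

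The vector $l'_\mu$ takes only $n!$ values $l'$. For each of them $F_w(\mu-kl';k)$ is a nonzero rational function of $(\mu,k)$. Choose a nonzero coefficient of its numerator, regarded as a polynomial in $k$. We take for $Q$ the product of these coefficients over all $w$ and $l'$, times finitely many factors $\mu_i-\mu_j-c$ that keep the parts of $\mu$ apart.
\end{proof}

It remains to match the Bruhat intervals in Proposition \ref{generic} with the conditions (\ref{A}) and (\ref{B}). For this we need an elementary observation.

\begin{lemma}\label{sort}
Let $x,y\in\Z^n$ have partial sums $X_r\le Y_r$, with $X_n=Y_n$. Suppose that $x_{r'}\le x_r+1$ whenever $r<r'$. Then $x^+\trianglelefteq y^+$.
\end{lemma}

\begin{proof}
We may replace $y$ by $y^+$. If $x_{r+1}=x_r+1$ then
\[
2Y_r\ge Y_{r-1}+Y_{r+1}\ge X_{r-1}+X_{r+1}=2X_r+1,
\]
so $Y_r\ge X_r+1$. Exchanging $x_r$ and $x_{r+1}$ therefore preserves the hypotheses. Repeated exchanges sort $x$.
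\end{proof}

Part (i) of the next lemma is the type $A$ theorem of Haines and Ng\^o \cite{HN}, which extends the minuscule case in \cite{KR}. Part (ii) is the refinement we require. The inequality (\ref{flag}) below is closely related to Schremmer's criterion for the Bruhat order \cite{Sch}.

\begin{lemma}\label{adm}
Let $\lambda\in\Z^n$ and $w=\tau_\beta\sigma\in W$, and suppose that $(w\varpi_j-\varpi_j)^+\trianglelefteq\lambda^+$ for all $j$.
\begin{itemize}
\item[(i)] We have $w\le\tau_\gamma$ for some rearrangement $\gamma$ of $\lambda$.
\item[(ii)] If also $\beta\le\lambda$, then $\gamma$ can be chosen with $\gamma\le\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We describe an ordering of $\{1,\dots,n\}$ by its initial segments $S_1\subset\dots\subset S_n$. For $x\in\Z^n$, let $x_{\langle S\rangle}$ be the rearrangement of $x$ that decreases along $S$. Choose an ordering $K$ along which the points of the alcove $w\mathfrak{a}$ have decreasing coordinates, and put
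\[
J_r:=\sigma^{-1}K_r,\qquad m_r:=\lambda_1^++\dots+\lambda_r^+-\beta(K_r).
\]
Call an ordering $S$ \emph{allowed} if $\varpi_i(S_r)\le\varpi_i(K_r)+m_r$ for all $i$ and $r$. Write $S\geq S'$ if $\varpi_i(S_r)\ge\varpi_i(S'_r)$ for all $i$ and $r$. Since $w\varpi_j=\beta+\sigma\varpi_j$, the hypothesis shows that $J$ is allowed.

Let $S$ be allowed with $S\ge J$, and put $\gamma:=\lambda_{\langle S\rangle}$. For all $i,j,r$ we have
\begin{equation}\label{flag}
\begin{aligned}
(w\varpi_j-\varpi_i)(K_r)&=\gamma(S_r)-m_r+\varpi_j(J_r)-\varpi_i(K_r)\\
&\le(\gamma+\varpi_j-\varpi_i)(S_r).
\end{aligned}
\end{equation}
The vector $w\varpi_j$ decreases weakly along $K$, and $\varpi_i\in\{0,1\}^n$. So Lemma \ref{sort} and (\ref{tableau}) give $w\le\tau_\gamma$. Taking $S=J$ proves (i).

For (ii), let $I$ list the positions by decreasing parts of $\lambda$, with equal parts taken from left to right. Every $\lambda-\varpi_i$ decreases weakly along $I$. Hence $\beta\le\lambda$ implies that $I$ is allowed.

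Next we find an allowed $S$ with $S\ge I$ and $S\geq J$. Take a partition $\Lambda$ with very large gaps, and define $\chi\in\Z^n$ by $\chi(K_r)=\Lambda_1+\dots+\Lambda_r-m_r$. By (\ref{tableau}), $S$ is allowed if and only if $\chi\le\Lambda_{\langle S\rangle}$. Likewise $S\ge S'$ if and only if $\Lambda_{\langle S\rangle}\le\Lambda_{\langle S'\rangle}$. Deodhar's lemma \cite{De} states that the elements of a parabolic coset lying above a given element, if there are any, include a least one. Apply it to the coset $S_ny$, where $y\cdot0=\Lambda$, and to the shortest element taking $0$ to $\chi$. It shows that there is a least rearrangement of $\Lambda$ above $\chi$. So there is a greatest allowed ordering $S$, and it satisfies $S\ge I$ and $S\ge J$.

For $\gamma=\lambda_{\langle S\rangle}$ we have already shown that $w\le\tau_\gamma$. Finally, $S\ge I$ gives $(\gamma-\varpi_i)(S_r)\le(\lambda-\varpi_i)(I_r)$, and so $\gamma\le\lambda$ by Lemma \ref{sort} and (\ref{tableau}).
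\end{proof}

\begin{theorem}\label{converse}
For each $\lambda\in\Z^n$ there is a nonzero polynomial $Q_\lambda$ in $n$ variables such that the following hold whenever $Q_\lambda(\mu)\ne0$, for both the Macdonald and the Jack polynomials.
\begin{itemize}
\item[(i)] $E_\nu$ occurs in $E_\lambda E_\mu$ if and only if (\ref{A}) and (\ref{B}) hold.
\item[(ii)] $E_\nu$ occurs in $P_{\lambda^+}E_\mu$ if and only if (\ref{A}) holds.
\end{itemize}
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{main} and Corollary \ref{sym}. It is enough to prove sufficiency for the Jack polynomials. By including linear factors in $Q_\lambda$ we may assume that the parts of $\mu$ are far apart, in terms of $\lambda$.

If $\LR(\kappa,\kappa';\kappa'')\ne0$ for partitions, then $z^{\kappa''-\kappa'}$ occurs in $s_\kappa$, and so $(\kappa''-\kappa')^+\trianglelefteq\kappa$. Suppose that (\ref{A}) holds. The case $j=0$ shows that $\nu^+-\mu^+$ is bounded in terms of $\lambda$. Let $\sigma\mu$ be the rearrangement of $\mu$ whose parts are in the same order as those of $\nu$. Put $\beta:=\nu-\sigma\mu$ and $w:=\tau_\beta\sigma$, so that $\nu=w\mu$.

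Subtracting $\varpi_j$ does not change the order of the parts of $\mu$ or of $\nu$. Hence $(\nu-\varpi_j)^+-(\mu-\varpi_j)^+$ is a rearrangement of $w\varpi_j-\varpi_j$, and $(\nu-\varpi_j)^+-\mu^+$ is a rearrangement of $\beta-\varpi_j$. So (\ref{A}) implies $(w\varpi_j-\varpi_j)^+\trianglelefteq\lambda^+$ for all $j$, and (\ref{B}) implies $\beta\le\lambda$.

Under (\ref{A}) and (\ref{B}), Lemma \ref{adm}(ii) gives $w\le\tau_\gamma$ with $\gamma\le\lambda$. The monomial $z^\gamma$ occurs in $E_\lambda$, so Proposition \ref{generic} with $f=E_\lambda$ proves (i). Under (\ref{A}) alone, Lemma \ref{adm}(i) gives $w\le\tau_\gamma$ with $\gamma^+=\lambda^+$. The monomial $z^\gamma$ occurs in $P_{\lambda^+}$, whose coefficients are nonnegative for $k>0$ \cite{KS}. Proposition \ref{generic} with $f=P_{\lambda^+}$ proves (ii).
\end{proof}

In particular, for generic $\mu$ the terms of $P_\kappa E_\mu$ are indexed by the admissible set $\{w:w\le\tau_\gamma\text{ for some }\gamma\text{ with }\gamma^+=\kappa\}$ of Kottwitz and Rapoport \cite{KR}. For $\kappa=(1,0,\dots,0)$ this set has $2^n-1$ elements, and we recover the sum over nonempty subsets of $\{1,\dots,n\}$ in the Pieri-type formula of \cite{B1}.

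\end{document}
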